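\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{athm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\PP{\mathbb P}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cO{\mathcal O}\def\cV{\mathcal V}
\def\fm{\mathfrak m}\def\fX{\mathfrak X}\def\fY{\mathfrak Y}
\def\Spec{\operatorname{Spec}}\def\Spf{\operatorname{Spf}}
\def\Der{\operatorname{Der}}\def\Ext{\operatorname{Ext}}
\def\gr{\operatorname{gr}}\def\Fit{\operatorname{Fit}}

\begin{document}
\title[Hulls of minimal manifolds]{Hulls of minimal manifolds: a converse to Murphy's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

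\begin{abstract}
The formal deformations of a compact complex manifold are parametrized by a complete local ring, its hull. Even for a projective manifold, the family over the hull need not be algebraic, so Artin's theorem does not tell us whether the ring is. We prove that the hull of every compact K\"ahler manifold with semiample canonical bundle is the completion of an algebra of finite type, and is defined over $\QQ$ up to a smooth factor. For these manifolds, this is the converse to Vakil's Murphy's law. There are two steps. A relative hard Lefschetz theorem over Artin rings shows that the non-algebraic deformations split off from the hull as free variables. We then show that the remaining factor carries a family of proper algebraic spaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Once a deformation problem is known to have a hull, one wants to know what sort of ring the hull can be. Schlessinger's criteria \cite{sc} produce a complete Noetherian local ring, and Osserman's framework \cite{os} bounds its dimension by the cohomology of sheaves of local automorphisms, deformations and obstructions. Vakil \cite{va} showed that every singularity of finite type over $\mathbb Z$ occurs, up to a smooth factor, already for surfaces with very ample canonical bundle. We take up the opposite question: can anything else occur?

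If an ample line bundle extends to all deformations, the answer is no, by the theorems of Grothendieck and Artin \cite{ar1}. But for K3 surfaces, abelian varieties, and many varieties fibered in them, no ample bundle extends and the general deformation is not algebraic. The hull is then given by power series with no evident algebraic origin. We show that it is nevertheless algebraic whenever the canonical bundle is semiample.

\subsection{Statements}

We work over $\CC$. We call a complete local ring {\bf algebraic} if it is the completion of a $\CC$-algebra of finite type at a maximal ideal. We call a formal scheme, proper over a complete local ring $R$, {\bf effective} if it is the completion of a proper algebraic space over $R$. Our two main results are the following.

\begin{thm}\label{main-alg}
Let $X$ be a connected compact K\"ahler manifold with $\omega_X$ semiample, and let $R$ be the hull of its deformation functor. Then:
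\begin{itemize}
\item[(i)] $R$ is algebraic;
\item[(ii)] there are a scheme $Z$ of finite type over $\QQ$, a point $z\in Z(\CC)$, and an integer $s$ such that $R[[u_1,\dots,u_s]]\cong\widehat\cO_{Z_\CC,z}$.
\end{itemize}
\end{thm}

\begin{thm}\label{main-split}
Suppose further that $X$ is projective. Let $X\to B$ be its Iitaka fibration, and put $c=h^2(X,\cO_X)-h^2(B,\cO_B)$. Then there is an isomorphism
$$R\cong R_0[[t_1,\dots,t_c]]$$
such that the restriction of the versal family to $t_1=\dots=t_c=0$ is effective.
\end{thm}

By Artin approximation \cite{ar0}, (i) says that the Kuranishi space of $X$ is isomorphic to the germ of a scheme of finite type. By (ii) and \cite{va}, the singularities of these Kuranishi spaces are, up to smooth factors, precisely those of schemes of finite type over $\QQ$. No hypothesis is placed on the singular fibers of $X\to B$, and $R$ may be reducible or non-reduced.

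We do not settle the question for arbitrary projective manifolds, and as far as we know it is open. The abundance conjecture says that our hypothesis holds whenever $\omega_X$ is nef. A proof of it has been announced by OpenAI (see the account in \cite{mat}); we do not use this.

The idea is as follows. The obstruction to extending an ample bundle is a vector in $H^2(X,\cO_X)$ with coefficients in $R$. The $t_i$ are its coordinates modulo $H^2(B,\cO_B)$. We construct derivations of the whole ring $R$ transverse to the $t_i$, which forces the splitting. On the locus $t=0$, the ample bundle extends up to a twist coming from $B$, and this turns out to be enough for effectivity.

The closest earlier work concerns the Kodaira problem, which asks whether a K\"ahler manifold has small projective deformations. Kodaira \cite{kod} deformed elliptic surfaces by regluing along the fibers, and Claudon, H\"oring and Lin \cite{chl} did so for torus fibrations. Cao \cite{cao} used a hard Lefschetz theorem to prove surjectivity of $H^1(X,T_X)\to H^2(X,\cO_X)$ under a curvature hypothesis. The existence of algebraic approximations of minimal K\"ahler varieties is proved in \cite{min}, and we make no claim to it. These results provide particular families through $X$, whereas we need vector fields on the entire, possibly singular, deformation space. Our way of killing obstructions, by mapping them injectively to a topological invariant, goes back to Deligne \cite{de} and Bloch \cite{bl}. Lemma \ref{pluri} is a version of a theorem of Levine \cite{le}, and the induction in \S\ref{sec:twist} is modeled on Artin's treatment of Moishezon spaces in \S 7 of \cite{ar2}.

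\subsection*{A word on the use of Hodge theory}
We need only one theorem about Hodge modules. It concerns the constant sheaf on a single manifold, and we state it below in elementary terms. For projective $X$ we use only its projective case, which is in \cite{sa1}. The three other results on which we rely most are stated in Appendix \ref{app}.

\subsection{Review of Saito}

Artin rings are local $\CC$-algebras with residue field $\CC$. A surjection $A'\to A$ with kernel $I$ is {\bf small} if $I\fm_{A'}=0$. Deformations over Artin rings are taken in the analytic category. For projective manifolds, GAGA identifies them and their coherent cohomology with the algebraic ones.

Let $Y$ be a compact K\"ahler manifold of pure dimension $n$, let $Y_A$ be a deformation of $Y$ over $A$, and let $g:Y_A\to\PP^N$ be a morphism. We write $\Omega^p_A$, $\omega_A$ and $T_A$ for the sheaves of relative forms, top forms and vector fields.

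\begin{defn}
Let $U\subseteq\PP^N$ be an open set with coordinates $z_1,\dots,z_N$, and put $g_a=g^*z_a$. On $g^{-1}(U)$ we define a complex $\cD_A$ by
$$\cD^i_A=\Omega^{n+i}_A[\tau_1,\dots,\tau_N],\qquad \nabla=d+\sum_a\tau_a\,dg_a\wedge{}.$$
We filter it by letting $F_p\cD^i_A$ consist of the polynomials of degree at most $p+i$ in $\tau$. For $j\geq0$ we put
$$\cV^j_A=g_*\{\alpha\in\Omega^{n-j}_A: dg_a\wedge\alpha=0\text{ for all }a\}.$$
\end{defn}

The $\cV^j_A$ do not depend on the coordinates, and are coherent sheaves on $\PP^N$. Directly from the definition,
\begin{equation}\label{ends}
\gr_0\cD_A=\omega_A,\qquad R^{-j}g_*\gr_j\cD_A=\cV^j_A.
\end{equation}

\begin{thm}[Saito]\label{saito}
Let $A=\CC$, and let $\lambda\in H^1(Y,\Omega^1_Y)$ be a non-zero multiple of a K\"ahler class. Then:
\begin{itemize}
\item[(i)] $R^ig_*F_p\cD_\CC\to R^ig_*\cD_\CC$ is injective for all $i$ and $p$;
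\item[(ii)] cup product with $\lambda^j$ is an isomorphism $\cV^j_\CC\to R^jg_*\omega_Y$.
\end{itemize}
\end{thm}

Indeed, up to a shift of the filtration, $Rg_*(\cD_\CC,F)$ is the direct image of the filtered $D$-module $\omega_Y$, and (i) is its strictness. The relative hard Lefschetz theorem says that $\lambda^j$ maps $F_{p+j}R^{-j}g_*\cD_\CC$ isomorphically onto $F_pR^jg_*\cD_\CC$. Taking graded pieces at $p=0$ gives (ii), by (i) and \eqref{ends}. For an ample class this is Th\'eor\`eme 5.3.1 of \cite{sa1}. For a K\"ahler class see \cite{sa2}, with the proof given in \cite{sa3}, and also \cite{mo}. Statement (ii) is closely related to work of Takegoshi \cite{ta}.

\section{Direct images over Artin rings}

We show that Theorem \ref{saito} persists under arbitrary infinitesimal deformations of $Y$ and $g$. Given $Y_{A'}$ and $g$ over $A'$, we give each quotient of $A'$ the restricted data.

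\subsection{The unfiltered complex}

Without its filtration, $\cD_A$ does not detect the deformation.

\begin{lem}\label{crystal}
For any surjection $A'\to A$, the maps $R^ig_*\cD_{A'}\to R^ig_*\cD_A$ are surjective.
\end{lem}

\begin{proof}
The space $Y_{A'}$ is glued from trivial deformations by a cocycle in $\exp(T_Y\otimes\fm_{A'})$. Let $\cA^\bullet$ be the sheaf of smooth complex forms on $Y$, and $\cA^0(T_Y)$ the sheaf of smooth vector fields of type $(1,0)$. The sheaf of groups $\exp(\cA^0(T_Y)\otimes\fm_{A'})$ has a finite central filtration with fine quotients, so our cocycle is a coboundary in it. This sheaf acts on the differential graded algebra $\cA^\bullet\otimes A'$ through Lie derivatives. Correcting the local inclusions of holomorphic forms by this action, we obtain a global homomorphism of differential graded $A'$-algebras
$$\iota:\Omega^\bullet_{A'}\to\cA^\bullet\otimes A'$$
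which reduces to the usual inclusion modulo $\fm_{A'}$. It induces a map of complexes
\begin{equation}\label{smooth}
\cD_{A'}\to\Big((\cA^{n+\bullet}\otimes A')[\tau],\ d+\sum_a\tau_a\,d\iota(g_a)\wedge{}\Big).
\end{equation}
Modulo $\fm_{A'}$ this is a quasi-isomorphism: filtering both sides by holomorphic degree, the graded pieces are the Dolbeault resolutions of the $\Omega^p_Y[\tau]$. All terms are flat over $A'$, so by induction on length \eqref{smooth} is a quasi-isomorphism, and so is its reduction to $A$.

Write $\iota(g_a)=g_a|_Y+h_a$, with $h_a\in\cA^0\otimes\fm_{A'}$. The $h_a$ are nilpotent, so $\exp(\sum_a\tau_ah_a)$ is a polynomial in $\tau$. Multiplication by it identifies the target of \eqref{smooth} with the corresponding complex for $Y$, tensored with $A'$. Hence $R^ig_*\cD_{A'}\cong(R^ig_*\cD_\CC)\otimes A'$, compatibly with reduction to $A$.
\end{proof}

\subsection{The filtration}

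\begin{prop}\label{exact}
Let $A'\to A$ be small, with kernel $I$. For all $i$ and $p$, the following sequence is exact:
$$0\to(R^ig_*\gr_p\cD_\CC)\otimes I\to R^ig_*\gr_p\cD_{A'}\to R^ig_*\gr_p\cD_A\to0.$$
\end{prop}

\begin{proof}
The sequence $0\to\cD_\CC\otimes I\to\cD_{A'}\to\cD_A\to0$ is exact on each $F_p$. Its connecting maps vanish by Lemma \ref{crystal}. So the connecting map
$$R^ig_*F_p\cD_A\to(R^{i+1}g_*F_p\cD_\CC)\otimes I$$
becomes zero in $(R^{i+1}g_*\cD_\CC)\otimes I$, and it is itself zero by Theorem \ref{saito} (i). We therefore have short exact sequences of the stated form for $\cD$ and for each $F_p\cD$.

Comparing them, induction on length shows that $R^ig_*F_p\cD\to R^ig_*\cD$ is injective over every quotient of $A'$. Over each such ring it follows that $R^ig_*\gr_p\cD=R^ig_*F_p\cD/R^ig_*F_{p-1}\cD$. The nine lemma now gives the result.
\end{proof}

When $N=0$ we have $\gr_p\cD_A=\Omega_A^{n-p}[p]$, and we recover a theorem of Deligne \cite{de}.

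\begin{cor}\label{free}
Each $H^q(Y_A,\Omega^p_A)$ is a free $A$-module, whose formation commutes with passing to quotients of $A$.
\end{cor}

\subsection{Lefschetz structure}

Let $\lambda$ be as in Theorem \ref{saito}, and use Corollary \ref{free} to lift it to $\ell\in H^1(Y_A,\Omega^1_A)$. In the derived category of $\PP^N$ we have morphisms
$$\sigma_j:\cV^j_A[-j]\to Rg_*\Omega^{n-j}_A[-j]\xrightarrow{\ \ell^j\ }Rg_*\omega_A.$$
For $A=\CC$, the following is a form of Koll\'ar's decomposition \cite{kol}.

\begin{thm}\label{lef}
The sum of the $\sigma_j$ is an isomorphism $\bigoplus_{j\geq0}\cV^j_A[-j]\to Rg_*\omega_A$.
\end{thm}

\begin{proof}
We must show that each $\ell^j:\cV^j_A\to R^jg_*\omega_A$ is an isomorphism. By \eqref{ends} and Proposition \ref{exact}, both sides take small extensions to short exact sequences. Cup product maps one sequence to the other, and acts by $\lambda^j$ on the left-hand terms. We conclude by Theorem \ref{saito} (ii), the five lemma, and induction on length.
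\end{proof}

If the canonical bundle comes from $\PP^N$, this becomes a statement about the sheaf $T_A$ of infinitesimal automorphisms. We write $v\cdot\ell\in H^2(Y_A,\cO)$ for the contraction of $v\in H^1(Y_A,T_A)$ with $\ell$.

\begin{cor}\label{cy}
Suppose that $\omega_A\cong g^*\cO(a)$ for some $a$. Then:
\begin{itemize}
\item[(i)] $H^2(\PP^N,g_*\cO_{Y_A})\to H^2(Y_A,\cO)$ is injective, and
$$H^2(Y_A,\cO)=H^2(\PP^N,g_*\cO_{Y_A})+H^1(Y_A,T_A)\cdot\ell;$$
\item[(ii)] for any quotient $\bar A$ of $A$, the map $g_*\cO_{Y_A}\to g_*\cO_{Y_{\bar A}}$ is surjective, and so is the induced map on $H^2(\PP^N,-)$.
\end{itemize}
\end{cor}

\begin{proof}
Twisting Theorem \ref{lef} by $\cO(-a)$ gives
$$H^2(Y_A,\cO)=\bigoplus_{j=0}^2H^{2-j}(\PP^N,\cV^j_A(-a)),\qquad \cV^0_A(-a)=g_*\cO_{Y_A}.$$
For $j\geq1$, the map $\sigma_j$ factors through $\ell:Rg_*\Omega^{n-1}_A[-1]\to Rg_*\omega_A$. Under the identification $\Omega_A^{n-1}\otimes\omega_A^{-1}=T_A$, cup product with $\ell$ is contraction with $\ell$, up to sign. This proves (i).

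The first part of (ii) is Proposition \ref{exact} with $i=p=0$. For the second, the displayed decomposition is compatible with reduction to $\bar A$. Reduction is surjective on $H^2(Y_A,\cO)$ by Corollary \ref{free}, hence on each summand.
\end{proof}

\section{Twisted polarizations}\label{sec:twist}

In this section $R$ is any complete Noetherian local $\CC$-algebra with residue field $\CC$ and maximal ideal $\fm$. Hats denote $\fm$-adic completion, and we use the Zariski topology on formal schemes. We use Grothendieck's existence theorem freely: coherent sheaves on, and morphisms between, the completions of proper algebraic spaces over $R$ algebraize uniquely (\cite{ega}, \S 5; \cite{kn}, V.6).

\subsection{Definitions and basic properties}

Fix a projective $R$-scheme $S$ and a proper adic morphism of formal schemes $f:\fX\to\widehat S$. For a scheme $V$ projective over $S$, write $\fX_V=\fX\times_{\widehat S}\widehat V$.

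\begin{defn}
A {\bf twisted polarization} of $f$ consists of a finite affine cover $\{U_i\}$ of $\widehat S$, line bundles $L_i$ on $f^{-1}(U_i)$ which are ample modulo $\fm$, and isomorphisms $\varphi_{ij}:L_j\to L_i$ over $U_{ij}$, such that
$$\varphi_{ij}\varphi_{jk}=f^*(a_{ijk})\,\varphi_{ik}$$
for some units $a_{ijk}$ on $U_{ijk}$.
\end{defn}

\begin{lem}\label{thick}
Let $\fY\subseteq\fY'$ be proper formal schemes over $R$, with $\fY$ defined by a nilpotent ideal. If $\fY$ is effective, so is $\fY'$.
\end{lem}

\begin{proof}
We may assume that the ideal has square zero. Write $\fY=\widehat Y$, and write the ideal as $\widehat I$ with $I$ coherent on $Y$. Let $\cO'_k=\cO_{\fY'}/\fm^k\cO_{\fY'}$, and let $I_k$ be the image of $\widehat I$ in $\cO'_k$. Pulling back $\cO'_k$ along $\cO_Y\to\cO_Y/\fm^k\cO_Y$ gives compatible $R$-algebra extensions $E_k$ of $\cO_Y$ by $I_k$.

By the Artin--Rees lemma, the systems $(I_k)$ and $(I/\fm^kI)$ are pro-isomorphic. The cotangent complex $L_{Y/R}$ is pseudo-coherent, so the theorem on formal functions gives
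$$\Ext^1(L_{Y/R},I)=\varprojlim_k\Ext^1(L_{Y/R},I_k).$$
There is thus a square-zero extension $Y'$ of $Y$ by $I$ whose pushout to $I_k$ is isomorphic to $E_k$ for every $k$. These isomorphisms form torsors under the finite length modules $\Der_R(\cO_Y,I_k)$, so they can be chosen compatibly. The resulting maps $\cO_{Y'}\to\cO'_k$ induce $\widehat{Y'}\cong\fY'$, by the five lemma.
\end{proof}

\begin{lem}\label{untwist}
Suppose that $f$ has a twisted polarization, and let $V\subseteq S$ be a non-empty reduced closed subscheme. Then there is a closed subscheme $Z\subseteq V$ with $|Z|\neq|V|$ for which one of the following holds:
\begin{itemize}
\item[(i)] $\fX_V=\fX_Z$;
\item[(ii)] there is a projective morphism $V'\to V$, an isomorphism over $V\smallsetminus Z$, with $\fX_{V'}$ effective.
\end{itemize}
\end{lem}

\begin{proof}
Let $E_i$ be the direct image of $L_i^{e}|_{\fX_V}$ on $U_i\cap\widehat V$. It is coherent, and for $e\gg0$ its pullback surjects onto $L_i^e|_{\fX_V}$ (\cite{ega}, 3.4.2 and 5.2.4). The $E_i$ are isomorphic on overlaps. Their Fitting ideals therefore glue, and come from ideals $\Fit_0\subseteq\Fit_1\subseteq\cdots$ of $\cO_V$. Choose an irreducible component $V_1$ of $V$, and let $r$ be minimal such that $\Fit_r$ does not vanish on $V_1$.

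If $r=0$, take $Z=V(\Fit_0)$. The ideal $\Fit_0$ annihilates the $E_i$, hence the $L_i^e|_{\fX_V}$, so (i) holds.

Suppose $r>0$. Let $V'$ be the blowup of $V_1$ along $\Fit_r$, and let $Z$ be the union of $V(\Fit_r)$ with the other components of $V$. On $\widehat{V'}$, the ideal generated by $\Fit_{r-1}$ is zero, and the one generated by $\Fit_r$ is invertible. Consequently the pullback of $E_i$, modulo its $\Fit_r$-torsion, is locally free of rank $r$ (Lemma 1 of \cite{li}). Let $M_i$ be the determinant of this locally free sheaf. The $\varphi_{ij}$ induce isomorphisms between the $M_i$ which fail the cocycle condition by the factor $a_{ijk}^{er}$. Hence the bundles $L_i^{er}\otimes M_i^{-1}$ glue to a line bundle on $\fX_{V'}$, which modulo $\fm$ is relatively ample over $V'$. Since $V'$ is projective over $R$, the formal scheme $\fX_{V'}$ is effective by \cite{ega}, 5.4.5.
\end{proof}

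\subsection{Effectivity}

\begin{thm}\label{eff}
If $f$ has a twisted polarization, then $\fX$ is effective.
\end{thm}

\begin{proof}
We show that $\fX_V$ is effective for every closed subscheme $V\subseteq S$, by Noetherian induction on $|V|$. By Lemma \ref{thick} we may assume that $V$ is reduced and non-empty. In case (i) of Lemma \ref{untwist} we are done by induction. So suppose we are in case (ii), and write $\fX_{V'}=\widehat{X'}$, with $X'$ proper over $V'$.

Let $Z_n$ be the $n$th infinitesimal neighborhood of $Z$ in $V$. By induction $\fX_{Z_n}=\widehat Y_n$, with $Y_n$ proper over $Z_n$. We have compatible isomorphisms
$$Y_n\cong Y_{n+1}\times_{Z_{n+1}}Z_n,\qquad X'\times_VZ_n\cong Y_n\times_VV',$$
because we have them after completion. Thus $W=\varinjlim Y_n$ is a Noetherian formal algebraic space, adic and proper over the completion $V_{/Z}$ of $V$ along $Z$. Let $T'\subseteq X'$ be the preimage of $Z$. Then $X'_{/T'}\to W$ is the base change along $W\to V_{/Z}$ of the completion of $V'\to V$, so it is a formal modification. Theorem \ref{contract} gives a proper morphism $X'\to X''$ over $R$ and a closed subset $T\subseteq X''$ with preimage $T'$, such that the morphism is an isomorphism away from $T$, and $X''_{/T}=W$.

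We check that $X''$ is proper over $R$. The space $P=X'\sqcup Y_1$ is proper over $R$, and $P\to X''$ is proper and surjective. Hence $X''$ is of finite type and universally closed over $R$. The composite $P\to P\times_RP\to X''\times_RX''$ is proper. It factors through the diagonal of $X''$, which is therefore universally closed, and so is a closed immersion.

Finally, reduce modulo $\fm^k$. The reductions of $X''$ and of $\fX_V$ are contractions of the reduction of $X'$ realizing the same formal modification. By the uniqueness in Theorem \ref{contract} they are isomorphic, compatibly in $k$. Hence $\widehat{X''}\cong\fX_V$.
\end{proof}

\section{Manifolds with semiample canonical bundle}

From now on, $X$ is a connected compact K\"ahler manifold of dimension $n$ with $\omega_X$ semiample. We write $(R,\fm)$ for its hull, $\fX$ for the versal formal family, and $X_k$ for the restriction of $\fX$ to $R_k=R/\fm^k$.

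\subsection{Derivations of the hull}

We use covers $\pi:Y\to X$ defined by equations $y_i^m=s_i$. Here the $y_i$ take values in $\omega_X$, and the $s_i\in H^0(X,\omega_X^m)$ have smooth divisors meeting transversally. Such a $Y$ is smooth. The pullback of a K\"ahler class is K\"ahler, as one sees by adding to the pulled back form a small multiple of $\sqrt{-1}\,\partial\bar\partial\sum_i|y_i|^2$, for any Hermitian metric on $\omega_X$.

\begin{lem}\label{pluri}
Let $m\geq2$, and let $s\in H^0(X,\omega_X^m)$ have smooth, possibly empty, zero divisor $D$. Let $A'\to A$ be small, and let $X_{A'}$ be a deformation of $X$. Then every lift of $s$ to $X_A$ lifts further to $X_{A'}$.
\end{lem}

\begin{proof}
Let $I$ be the kernel. Choose local lifts $s_\alpha$ to $X_{A'}$. The obstruction is the class of $u_{\alpha\beta}=s_\beta-s_\alpha$ in $H^1(X,\omega_X^m)\otimes I$.

Let $\pi:Y\to X$ be the cover $y^m=s$, let $\eta$ be the $n$-form on $Y$ given by $y$, and put $Y^\circ=Y\smallsetminus\pi^{-1}(D)$. In local coordinates with $s=x_1(dx_1\wedge\dots\wedge dx_n)^m$ and $w^m=x_1$, we have $\eta=mx_1\,dw\wedge dx_2\wedge\dots\wedge dx_n$. So $u\mapsto(u/s)\eta$ identifies $\omega_X^m$ with an eigensheaf of $\pi_*\omega_Y$, for a non-trivial character of $\mu_m$. We claim that the composite
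\begin{equation}\label{inj}
H^1(X,\omega_X^m)\to H^1(Y,\omega_Y)\to H^{n+1}(Y,\CC)\to H^{n+1}(Y^\circ,\CC)
\end{equation}
is injective. The first map is the inclusion of a summand, and the second is injective by Hodge theory. The kernel of the third is the image of the Gysin map from $\pi^{-1}(D)$, so $\mu_m$ acts trivially on it. This proves the claim.

Since $Y^\circ$ is unramified over $X$, it inherits a deformation $Y^\circ_{A'}$. There, $s_\alpha$ has a unique $m$th root $\eta_\alpha$ lifting $\eta$. The $\eta_\alpha$ glue to a relative $n$-form $\eta_A$ on $Y^\circ_A$, and
$$\eta_\beta-\eta_\alpha=\tfrac1m(u_{\alpha\beta}/s)\,\eta.$$
Up to a non-zero constant, the image of the obstruction under \eqref{inj} is therefore the image of $[\eta_A]$ under the connecting map of the sequence of de Rham complexes
$$0\to\Omega^\bullet_{Y^\circ}\otimes I\to\Omega^\bullet_{Y^\circ_{A'}/A'}\to\Omega^\bullet_{Y^\circ_A/A}\to0.$$
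These complexes resolve the constant sheaves $I$, $A'$ and $A$, so the connecting map is zero.
\end{proof}

\begin{notn}
Fix $m\geq2$ with $\omega_X^m$ globally generated. By Bertini's theorem, choose sections $s_0,\dots,s_N$ with no common zero, whose divisors are smooth and meet transversally. Use Lemma \ref{pluri} to lift them compatibly to all $X_k$. They define morphisms $g:X_k\to\PP^N$. On $X$, the Stein factorization of $g$ is the Iitaka fibration $X\to B$. We put
$$F=H^2(\PP^N,g_*\cO_X)=H^2(B,\cO_B).$$
Fix also a non-zero multiple $\lambda\in H^1(X,\Omega^1_X)$ of a K\"ahler class.
\end{notn}

\begin{prop}\label{descend}
The map $F\to H^2(X,\cO_X)$ is injective. Moreover, for each $k$:
\begin{itemize}
\item[(i)] every element of $H^2(X,\cO_X)/F$ has the form $v\cdot\lambda$, for some $v\in H^1(X,T_X)$ which lifts to $H^1(X_k,T_{X_k/R_k})$;
\item[(ii)] the map $g_*\cO_{X_{k+1}}\to g_*\cO_{X_k}$ is surjective, and so is the induced map on $H^2(\PP^N,-)$.
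\end{itemize}
\end{prop}

\begin{proof}
Let $\pi:Y_k\to X_k$ be the cover given by $y_i^m=s_i$ for $0\leq i\leq N$, with its action of $G=\mu_m^{N+1}$. It is a deformation of the K\"ahler manifold $Y=Y_1$. The $y_i$ define $g':Y_k\to\PP^N$ with $g'^*\cO(1)=\pi^*\omega_{X_k/R_k}$. By adjunction,
$$\omega_{Y_k/R_k}\cong g'^*\cO\big(1+(N+1)(m-1)\big).$$
Lift $\lambda$ to a class $\ell$ on $X_k$. Corollary \ref{cy} then applies to $Y_k$, $g'$ and $\pi^*\ell$.

We now take $G$-invariants, which is an exact operation. If $\rho:\PP^N\to\PP^N$ raises coordinates to the $m$th power, then $\rho g'=g\pi$, so $(\rho_*g'_*\cO_{Y_k})^G=g_*\cO_{X_k}$. This gives the injectivity statement and (ii).

An invariant derivation of $\pi_*\cO_{Y_k}$ restricts to a derivation of $\cO_{X_k}$. The resulting map $H^1(Y_k,T_{Y_k/R_k})^G\to H^1(X_k,T_{X_k/R_k})$ takes contraction with $\pi^*\ell$ to contraction with $\ell$. Hence
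$$H^2(X_k,\cO)=H^2(\PP^N,g_*\cO_{X_k})+H^1(X_k,T_{X_k/R_k})\cdot\ell.$$
The left side surjects onto $H^2(X,\cO_X)$ by Corollary \ref{free}, and (i) follows.
\end{proof}

A derivation $D\in\Der_\CC(R,R)$ has a value $v(D)\in\Der_\CC(R,\CC)=H^1(X,T_X)$ at the closed point.

\begin{cor}\label{der}
The map $\Der_\CC(R,R)\to H^2(X,\cO_X)/F$ given by $D\mapsto v(D)\cdot\lambda$ is surjective.
\end{cor}

\begin{proof}
Let $N_k\subseteq H^1(X,T_X)$ be the image of $\Der_\CC(R,R_k)$. A class in $H^1(X_k,T_{X_k/R_k})$ lifting $v$ defines an extension of $X_k$ to $R_k[\epsilon]$. Since $R$ is a hull, this extension is induced by a homomorphism $R\to R_k[\epsilon]$ lifting the projection, that is, by a derivation $R\to R_k$. Its value at the closed point is $v$. By Proposition \ref{descend} (i), each $N_k$ therefore surjects onto $H^2(X,\cO_X)/F$.

The $N_k$ decrease, so they stabilize. The spaces $\Der_\CC(R,R_k)$ are finite-dimensional, so every element of $\bigcap_kN_k$ lifts to their inverse limit $\Der_\CC(R,R)$.
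\end{proof}

\subsection{Proof of the main theorems}

We begin with the splitting theorem.

\begin{proof}[Proof of Theorem \ref{main-split}]
Let $L$ be an ample bundle on $X$, and take $\lambda=c_1(L)$. We regard $\fX$ as a formal scheme. By Corollary \ref{free}, each $H^q(\fX,\cO)$ is a free $R$-module with reduction $H^q(X,\cO_X)$. In particular $H^1(\fX,\cO)\to H^1(X,\cO_X)$ is surjective, so $H^2(\fX,\fm\cO)\to H^2(\fX,\cO)$ is injective.

Choose a basis of $F$. By Proposition \ref{descend} (ii), it lifts to alternating \v Cech cocycles $b_1,\dots,b_r$ of $\cO_\fX$ for the cover by the sets $\{s_i\neq0\}$. Choose a finite affine cover $\{W_\alpha\}$ of $X$ trivializing $L$, with $W_\alpha\subseteq\{s_{i(\alpha)}\neq0\}$. Regard the $b_a$ also as cocycles for this cover. Choose further cocycles $e_1,\dots,e_c$ so that the $b_a$ and $e_j$ together give a basis of $H^2(\fX,\cO)$.

Lift the transition functions of $L$ to an alternating cochain of units $h_{\alpha\beta}$ on $\fX$. Its coboundary is $\exp(o)$, for a $2$-cocycle $o$ of $\fm\cO_\fX$. Expand the class of $o$ in our basis. By the injectivity noted above, we may change the lifts so that, as cocycles,
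\begin{equation}\label{obs}
o=\sum_ap_ab_a+\sum_jt_je_j,\qquad p_a,t_j\in\fm.
\end{equation}

On the first-order deformation with class $v$, the cocycle $o$ represents the obstruction to extending $L$. This obstruction is $v\cdot\lambda$, up to a universal non-zero constant (Theorem 3.3.11 of \cite{se}). So for any derivation $D$, the coordinates of $v(D)\cdot\lambda$ modulo $F$ are, up to this constant, the residues of $Dt_1,\dots,Dt_c$ modulo $\fm$. By Corollary \ref{der} there are derivations $D_1,\dots,D_c$ with $\det(D_it_j)$ a unit. Theorem \ref{zar} then gives $R=R_0[[t_1,\dots,t_c]]$.

Let $\fX_0$ be the restriction of $\fX$ to $R/(t)\cong R_0$. Let $S$ be the finite scheme over $\PP^N_{R_0}$ which algebraizes $g_*\cO_{\fX_0}$. We construct a twisted polarization of $\fX_0\to\widehat S$, for the cover of $\widehat S$ by the preimages of the standard affine opens.

By \eqref{obs}, on $\fX_0$ we have $o_{\alpha\beta\gamma}=b_{i(\alpha)i(\beta)i(\gamma)}$, where $b=\sum_ap_ab_a$ is a cocycle of $\fm\cO_{\widehat S}$. The cocycle identity for $b$ shows that, for fixed $i$, the units
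$$h_{\alpha\beta}\exp(-b_{i,i(\alpha),i(\beta)})$$
form a cocycle on $\{s_i\neq0\}$. They define a line bundle $L_i$ lifting $L$. The same identity shows that the units $\exp(b_{i,j,i(\alpha)})$ define an isomorphism between $L_i$ and $L_j$. It also shows that these isomorphisms fail the cocycle condition by the factor $\exp(\pm b_{ijk})$, which is a unit coming from $\widehat S$. So we have a twisted polarization, and $\fX_0$ is effective by Theorem \ref{eff}.
\end{proof}

The family $\fX_0$ is not versal when $c>0$, so Artin's algebraization theorem does not apply to it directly. The inclusion $R_0\subseteq R$ serves as a substitute for versality.

\begin{proof}[Proof of Theorem \ref{main-alg}]
Suppose first that $X$ is projective. The algebraization of $\fX_0$ is proper over $R_0$, and it is smooth because all its truncations are. Apply Theorem \ref{approx} to it. We obtain a $\CC$-algebra $C$ of finite type, a maximal ideal $\mathfrak n$, and a smooth proper algebraic space over $C$. This family agrees with $\fX_0$ under an isomorphism $C/\mathfrak n^2\cong R_0/\fm_{R_0}^2$, and $\widehat C_{\mathfrak n}$ has the same Hilbert function as $R_0$.

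Descend $C$ and its family to a finitely generated $\QQ$-subalgebra $\Lambda\subseteq\CC$, say $C=C_\Lambda\otimes_\Lambda\CC$. After inverting an element of $\Lambda$, we may assume that $\Lambda$ is smooth over $\QQ$ and $C_\Lambda$ is flat over $\Lambda$. Let $Z=\Spec C_\Lambda$, let $z$ be the point $C_\Lambda\to C/\mathfrak n=\CC$, and put $E=\widehat\cO_{Z_\CC,z}$. The completed local ring of $\Lambda\otimes_\QQ\CC$ at the image of $z$ is a power series ring $\CC[[u_1,\dots,u_s]]$. The ring $E$ is flat over it, and $E/(u)=\widehat C_{\mathfrak n}$.

The family over $Z$ gives a formal deformation of $X$ over $E$. Since $R$ is a hull, the map $R\to R/(t)\to C/\mathfrak n^2$ lifts to a homomorphism $R\to E$. The composite
$$R_0\subseteq R\to E\to\widehat C_{\mathfrak n}$$
is surjective modulo $\mathfrak n^2$, hence surjective. The Hilbert functions agree, so it is an isomorphism. Thus $R_0$ is algebraic, and so is $R=R_0[[t]]$. Next, the map $R_0[[u]]\to E$ is an isomorphism modulo $(u)$, and $E$ is flat over $\CC[[u]]$. So it is an isomorphism, and (ii) holds with $Z\times\mathbb A^c$ in place of $Z$.

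Now let $X$ be K\"ahler, and let $(K,0)$ be its Kuranishi space, so that $R=\widehat\cO_{K,0}$. By flatness of completion, $\Der_\CC(R,R)$ is generated by holomorphic vector fields on $K$. Let $W\subseteq H^1(X,T_X)$ be the space of their values at $0$. Integrating them gives a product decomposition of germs $K\cong K'\times\Delta$, with $\Delta$ a polydisc having tangent space $W$ (see \S 2.12 of \cite{fi}). For small $x\in\Delta$ we thus have $\widehat\cO_{K,x}\cong R$. By openness of versality \cite{bi}, this ring is a power series ring over the hull of the fiber $X_x$.

By Lemma \ref{pluri} and the theorem on formal functions, the sections $s_i|_X$ extend to the Kuranishi family. So $\omega_{X_x}$ is semiample for small $x$. Its Kodaira dimension $\kappa$ is the largest integer with $c_1(\omega)^\kappa\neq0$, and is independent of $x$. By the projective case, it now suffices to find arbitrarily small $x\in\Delta$ with $X_x$ projective.

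We use Green's density argument (compare Proposition 5.20 of \cite{vo}). If $\kappa\leq1$, put $P=0$. Otherwise let $P\subseteq H^2(X,\QQ)$ be the kernel of multiplication by $c_1(\omega_X)^{\kappa-1}$. In either case $P$ is a subvariation of Hodge structure over $\Delta$. We have $F\subseteq P^{0,2}$. Indeed, $F=0$ if $\kappa\leq1$, and otherwise $F\cdot c_1(\omega_X)^{\kappa-1}$ is pulled back from $H^{\kappa+1}(B,\Omega_B^{\kappa-1})$, which vanishes as $\dim B=\kappa$.

Take $\lambda$ to be a K\"ahler class. For $x\in\Delta$ and $\mu\in H^2(X,\mathbb R)$, consider the $(0,2)$-part of $\mu$ on $X_x$, modulo $P_x^{0,2}$. It vanishes at $(x,\mu)=(0,\lambda)$. Its derivative there with respect to $x$ is $v\mapsto\pm v\cdot\lambda$, which is surjective on $W$ by Corollary \ref{der}. By the implicit function theorem, there are pairs $(x,\mu)$ arbitrarily close to $(0,\lambda)$ with $\mu$ rational and
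$$\mu=\mu^{1,1}+\beta+\bar\beta,\qquad\beta\in P_x^{2,0}.$$
For pairs close enough to $(0,\lambda)$, the class $\mu^{1,1}$ is K\"ahler on $X_x$.

If $\kappa\leq1$, then $\beta=0$, and $X_x$ is projective by Kodaira's embedding theorem. Otherwise let $Y\subseteq X_x$ be the intersection of $\kappa-1$ general members of $|\omega_{X_x}^m|$. By Bertini's theorem, $Y$ is smooth and connected. We claim that $\beta|_Y=0$. This is clear if $Y$ is a curve. If not, it follows from
$$\int_Y\beta\wedge\bar\beta\wedge(\mu^{1,1})^{\dim Y-2}=0,$$
which holds because $\beta\cdot c_1(\omega)^{\kappa-1}=0$. So $\mu|_Y$ is a rational K\"ahler class, and $Y$ is projective. Two general points of $X_x$ lie on such a $Y$, and hence on a connected compact curve. By Campana's criterion \cite{ca}, a compact K\"ahler manifold with this property is Moishezon, and therefore projective.
\end{proof}

\subsection{Special cases and examples}

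When the base of the Iitaka fibration contributes nothing to $H^2(X,\cO_X)$, the factor $R_0$ has a simple meaning.

\begin{cor}
Let $X$ be projective with $\omega_X$ semiample, and suppose that $H^2(B,\cO_B)=0$. Let $L$ be ample, and let $R_L$ be the largest quotient of $R$ over which $L$ extends to every order. Then $R$ is a power series ring over $R_L$ in $h^2(X,\cO_X)$ variables. In particular, $R$ is smooth if and only if $R_L$ is.
\end{cor}

\begin{proof}
The bundle $L$ extends over an Artinian quotient of $R$ exactly when the class of $o$ vanishes there. Since $F=0$, equation \eqref{obs} and Corollary \ref{free} give $R_L=R/(t)$.
\end{proof}

\begin{ex}
Elliptic surfaces. If $X$ is a minimal projective surface of Kodaira dimension one, then $B$ is a curve and $c=p_g(X)$. The only summand in the proof of Corollary \ref{cy} is the one with $j=1$, which is the first cohomology of a sheaf of vertical vector fields. The corresponding deformations are Kodaira's regluings \cite{kod}. In higher dimension the summand with $j=2$ can also appear. It consists of vertical bivector fields, and accounts for fibers with symplectic or abelian factors.
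\end{ex}

\begin{ex}
Manifolds of general type. If $\omega_X$ is semiample and big, then $X\to B$ is birational and $B$ has rational singularities. Hence $c=0$, and the whole versal family is effective. For surfaces this is closely related to Artin's simultaneous resolution theorem \cite{ar3}. The family need not be projective. For instance, let $X$ be the minimal resolution of a quintic surface with one node. A line bundle extending to all deformations of $X$ is numerically a multiple of $\omega_X$, by the Noether--Lefschetz theorem, and so is not ample. Thus the twist in \S\ref{sec:twist} cannot be avoided by a better choice of $L$.
\end{ex}

\appendix
\section{Three quoted theorems}\label{app}

The first is Artin's theorem on contractions. We need just two facts about formal modifications, both in the chapter ``Algebraization of Formal Spaces'' of \cite{st}. If a proper morphism of Noetherian algebraic spaces is an isomorphism away from a closed subset of the target, then its completion along that subset is a formal modification. Also, formal modifications are preserved by adic base change of locally Noetherian formal algebraic spaces.

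\begin{athm}\label{contract}
(Artin, Theorem 3.1 of \cite{ar2}; over this base, Tag 0GIB of \cite{st})
Let $R$ be a complete Noetherian local ring. Let $X'$ be a separated algebraic space of finite type over $R$, and $T'\subseteq X'$ a closed subset. Let $X'_{/T'}\to W$ be a formal modification over $R$, with $W$ separated and $W_{\mathrm{red}}$ of finite type. Then there are an algebraic space $X''$ locally of finite type over $R$, a proper morphism $X'\to X''$, and a closed subset $T\subseteq X''$ with preimage $T'$, such that $X'\smallsetminus T'\cong X''\smallsetminus T$ and the completion along $T$ is identified with $X'_{/T'}\to W$. These data are unique up to unique isomorphism.
\end{athm}

The second holds for any category fibered in groupoids which is limit preserving on objects. We state the case we use.

\begin{athm}\label{approx}
(Conrad and de Jong \cite{cj}; Tag 07XB of \cite{st})
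Let $R$ be a complete Noetherian local $\CC$-algebra with residue field $\CC$, and $\mathcal X$ a smooth proper algebraic space over $R$. Then there are a $\CC$-algebra $C$ of finite type, a maximal ideal $\mathfrak n$, a smooth proper algebraic space $\mathcal X_C$ over $C$, and an isomorphism $R/\fm_R^2\cong C/\mathfrak n^2$ identifying the restrictions of $\mathcal X$ and $\mathcal X_C$, such that $\gr_{\fm_R}R\cong\gr_{\mathfrak n}C$ as graded algebras.
\end{athm}

\begin{athm}\label{zar}
(Nagata, Zariski and Lipman; Theorem 30.1 of \cite{ma})
Let $R$ be a complete Noetherian local $\CC$-algebra. Suppose that $t_1,\dots,t_c\in\fm_R$ and $D_1,\dots,D_c\in\Der_\CC(R,R)$ are such that $\det(D_it_j)$ is a unit. Then $R$ is the power series ring in $t_1,\dots,t_c$ over a $\CC$-subalgebra $R_0$.
\end{athm}

\end{document}
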